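\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definitionu}{Definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\h}{\mathfrak h}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathrm{End}}

\title[Bloch's conjecture for abelian threefolds]{Families of isogenous Jacobians and Bloch's conjecture for abelian threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

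\begin{document}

\begin{abstract}
I prove that the zero-cycles on an abelian threefold $A$ in characteristic $p$ are universally supported on a divisor if and only if $H^3(A,W\mathcal O_A)_\Q=0$, that is, if and only if $A$ has $p$-rank at most one. This is what the generalised Bloch conjecture predicts. For such threefolds the motive $\h^3(A)$ is a Tate twist of $\h^1$ of an abelian variety. It follows that $H^3(A)$ has coniveau one, and that every genus three curve of $p$-rank at most one has torsion Ceresa cycle modulo algebraic equivalence. The cycles required come from complete families of smooth curves with isogenous Jacobians.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $Y$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$.

\begin{definitionu}
The zero-cycles on $Y$ are \emph{universally supported on a divisor} if there is a divisor $D\subset Y$ such that $\CH_0(D_\Omega)_\Q\rightarrow \CH_0(Y_\Omega)_\Q$ is surjective for every algebraically closed field $\Omega\supset k$.
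\end{definitionu}

Over the complex numbers this condition forces $H^d(Y,\mathcal O_Y)=0$, and the converse is part of the generalised Bloch conjecture \cite{Blo80}. In characteristic $p>0$ the obstruction is instead $H^d(Y,W\mathcal O_Y)_\Q$, the part of the $d$th crystalline cohomology group on which Frobenius has slopes $<1$. Again one expects this to be the only obstruction.

For complex abelian varieties there is nothing to prove, since they all carry a non-zero form of top degree. In characteristic $p$ the obstruction can vanish. For an abelian surface this happens only in the supersingular case, where the surface is isogenous to the square of an elliptic curve. Dimension three is the first in which something else occurs: the obstruction vanishes whenever the $p$-rank is at most one. This is a four-dimensional locus in the moduli space, and at its generic points the abelian variety has endomorphism ring $\Z$. Endomorphisms therefore cannot supply the cycles that the conjecture requires. This article constructs them.

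To state the result, write $\h(A)=\bigoplus_i\h^i(A)$ for the canonical decomposition of the Chow motive of an abelian variety $A$. Let $I(A)\subset \CH_0(A)$ be the group of cycles of degree zero, and $I(A)^{*r}$ its $r$th power for the Pontryagin product.

\begin{theoremu}[\ref{main}]
Let $A$ be an abelian threefold over an algebraically closed field $k$ of characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item $A$ has $p$-rank at most one;
\item $H^3(A,W\mathcal O_A)_\Q=0$;
\item $\h^3(A)\cong \h^1(J)(-1)$ for some abelian variety $J/k$;
\item $I(A_\Omega)^{*3}=0$ for every algebraically closed $\Omega\supset k$;
\item the zero-cycles on $A$ are universally supported on a divisor.
\end{enumerate}
\end{theoremu}

For such a threefold the whole of $H^3(A,\Q_\ell)$ is supported on a divisor, as the generalised Tate conjecture predicts. Algebraic and numerical equivalence agree on $A$ up to torsion, and the Tate conjecture holds for the product of $A$ with any curve over a finitely generated field (Corollary \ref{conseq}). In dimension $g\geq4$ the corresponding conjecture concerns abelian varieties of $p$-rank at most $g-2$; I do not prove it here.

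Let me place this among earlier results. Bloch \cite{Blo76} proved that $I(A)^{*4}=0$ for every abelian threefold. The closest work is that of Fakhruddin \cite{Fak02}, who determined the rational Chow groups of supersingular abelian varieties, and of Gordon and Joshi \cite{GJ02} on their Griffiths groups. Supersingular threefolds form a single isogeny class, and for them (3) follows from the K\"unneth formula. Over $\overline\F_p$ the Chow groups of all abelian threefolds are small, by Soul\'e's Frobenius argument \cite{Sou84}, but that argument is specific to finite fields. To my knowledge the theorem was not known for the generic threefold of $p$-rank zero or one. As for one-cycles, the Ceresa cycle of a very general complex curve of genus three has infinite order modulo algebraic equivalence \cite{Cer83}. Non-hyperelliptic examples where it is torsion have been constructed using automorphisms of the curve \cite{BS23,LS24}. The examples obtained here form a locus of codimension two in $\mathcal M_3$, and need no automorphisms.

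The proof exploits the fact that in characteristic $p$ an abelian variety can move continuously inside its isogeny class, as shown by Oort \cite{Oor74} and Moret-Bailly \cite{MB81}. For a simple threefold $A$ of $p$-rank one, this produces a complete family $X\rightarrow B$ of smooth genus three curves, all of which map to $A$. The first cohomology of the fibres is constant in this family. The variation is nevertheless visible in the map
\[ c:H^3(A)\rightarrow H^1(B)(-1) \]
obtained by pulling back to $X$ and integrating along the fibres. This holds in any genus.

\begin{theoremu}[\ref{crit}]
Let $X\rightarrow B$ be a smooth projective family of curves of genus $g\geq2$ over a smooth projective curve, whose relative Jacobian is isogenous to $A\times B$. If $c=0$, then the family is isotrivial.
\end{theoremu}

The map $c$ is a form of the Johnson homomorphism, which records the monodromy on the two-step nilpotent quotient of the fundamental group of a fibre. The criterion is closely related to Morita's expression of $\kappa_1$ in terms of that homomorphism (see \cite{HR01}), but I will give a direct proof. Applied to the generic threefold of $p$-rank one, it shows that some non-zero primitive class in $H^3(A)$ comes from a curve. Chai's monodromy theorem \cite{Cha05} then shows that all classes do. Kimura's nilpotence theorem \cite{Kim05} turns this into an isomorphism of Chow motives, and that isomorphism specialises to every threefold of $p$-rank at most one.

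\subsection*{Notations and conventions}

Throughout, $k$ is algebraically closed of characteristic $p>0$, with $p=2$ allowed, and $\ell\neq p$ is a prime. I write $H^i(-)$ for geometric \'etale cohomology with coefficients in $\Q_\ell$. Curves, and the fibres of families of curves, are geometrically connected. A family is isotrivial if its map to the coarse moduli space is constant. Motives are contravariant Chow motives with rational coefficients, so that $\CH^i(M(-1))=\CH^{i-1}(M)$.

\section{Preliminaries on motives of abelian varieties}

This section collects the results on motives that will be needed, and reduces condition (3) to a statement in cohomology. Let $A$ be an abelian variety of dimension $g$. I will use the following facts.

\begin{itemize}
\item There is a canonical decomposition $\h(A)=\bigoplus_{i=0}^{2g}\h^i(A)$, in which $[n]^*$ acts on $\h^i(A)$ by $n^i$. It exists for abelian schemes over smooth varieties and commutes with base change \cite{DM91}.
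\item A symmetric ample class $\theta$ induces isomorphisms $\theta^{g-i}:\h^i(A)\rightarrow\h^{2g-i}(A)(g-i)$ for $i\leq g$. In particular $\h^i(A)^\vee\cong\h^i(A)(i)$ \cite{Kun93}.
\item The motive $\h^1(A)$ is a summand of the motive of a curve, and its endomorphism ring is $\End(A)_\Q^{\mathrm{op}}$. Hence every summand of $\h^1(A)$ is $\h^1$ of an abelian variety. Its only non-zero Chow group is $\CH^1(\h^1(A))=\Pic^0(A)_\Q$.
\item One has $I(A)^{*g}_\Q=\CH^g(\h^g(A))$ \cite{Bea86}.
\item Every homologically trivial endomorphism of $\h^i(A)$ is nilpotent \cite{Kim05}.
\item If $A$ is defined over a finitely generated field $F$ of characteristic $p$, then $H^1(A)$ is a semisimple Galois module, and all its Galois-equivariant endomorphisms come from $\End_F(A)\otimes\Q_\ell$. In particular the Tate conjecture holds for divisors on $A$. This is the theorem of Tate, Zarhin and Mori; see \cite[Ch.~XII]{MB85}.
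\end{itemize}

\begin{definition}
An abelian threefold $A/k$ \emph{has an intermediate Jacobian} if $\h^3(A)\cong\h^1(J)(-1)$ for some abelian variety $J/k$.
\end{definition}

This property depends only on the isogeny class of $A$.

\begin{proposition}\label{split}
Let $A/k$ be an abelian threefold and $J/k$ an abelian variety. Suppose that some morphism $\gamma:\h^1(J)(-1)\rightarrow\h^3(A)$ is surjective on $\ell$-adic cohomology. Then $A$ has an intermediate Jacobian.
\end{proposition}

\begin{proof}
Dualising $\gamma$ gives a morphism $\gamma':\h^3(A)\rightarrow\h^1(J)(-1)$ which is injective on cohomology. Choose a finitely generated subfield $F\subset k$ over which $A,J,\gamma$ and $\gamma'$ are defined. By semisimplicity, the realisation of $\gamma$ has a Galois-equivariant section $s$, and that of $\gamma'$ has a Galois-equivariant retraction $r$. The endomorphism $sr$ comes from $\End_F(J)\otimes\Q_\ell$, and $\gamma sr\gamma'=\mathrm{id}$. Thus the polynomial function
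\[ u\mapsto\det\left(\gamma u\gamma'\mid H^3(A)\right) \]
on $\End_F(J)\otimes\Q_\ell$ is non-zero. It is therefore non-zero at some $u\in\End_F(J)_\Q$.

Put $\epsilon=\gamma u\gamma'\in\End(\h^3(A))$. The traces of the powers of $\epsilon$ on $H^3(A)$ are, up to sign, intersection numbers, so its characteristic polynomial has rational coefficients. By Cayley--Hamilton there is a polynomial $P\in\Q[t]$ such that $1-\epsilon P(\epsilon)$ is homologically trivial, and hence nilpotent. So $\epsilon$ is invertible. It follows that $\gamma$ has a section, and $\h^3(A)$ is a summand of $\h^1(J)(-1)$.
\end{proof}

\begin{lemma}\label{spec}
\begin{enumerate}
\item Let $k'/k$ be an extension of algebraically closed fields. Then $A/k$ has an intermediate Jacobian if and only if $A_{k'}$ does.
\item Let $R$ be a discrete valuation ring, essentially of finite type over $\overline\F_p$, and $\mathcal A/R$ an abelian scheme of relative dimension three. If the geometric generic fibre of $\mathcal A$ has an intermediate Jacobian, then so does the geometric special fibre.
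\end{enumerate}
\end{lemma}

\begin{proof}
One direction of (1) is base change. For the other, spread out $J$, the two mutually inverse correspondences, and the rational equivalences expressing that they are inverse, over a smooth $k$-variety. Then restrict to a $k$-point.

For (2), replace $R$ by a localisation of its normalisation in a finite extension of its fraction field, so that $J$ and the isomorphism are defined over the fraction field. The Galois module $H^1(J)\cong H^3(\mathcal A_\eta)(1)$ is unramified. By the N\'eron--Ogg--Shafarevich criterion, $J$ extends to an abelian scheme over $R$. Specialisation of cycles on smooth projective $R$-schemes respects composition of correspondences \cite[\S20.3]{Ful98}, and takes the canonical projectors to the canonical projectors. Hence the isomorphism specialises.
\end{proof}

\section{An isotriviality criterion}\label{seccrit}

Let $B/k$ be a smooth, connected, projective variety, and $f:X\rightarrow B$ a smooth projective family of curves of genus $g\geq2$. Write $\omega$ for the relative canonical bundle. Suppose given an abelian variety $A/k$ and an isogeny
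\[ \varphi:\Pic^0_{X/B}\rightarrow A\times B. \]
There is then a morphism
\[ \iota:X\rightarrow A,\qquad x\mapsto\varphi\left(\mathcal O((2g-2)x)\otimes\omega^{-1}\right). \]
On a fibre, $\iota$ is an Abel--Jacobi embedding followed by an isogeny. Hence $\iota^*:H^1(A)\rightarrow H^1(X_b)$ is an isomorphism for every $b$.

\begin{definition}
The \emph{cylinder map} of the family is
\[ c=f_*\iota^*:H^3(A)\rightarrow H^1(B)(-1). \]
\end{definition}

Its formation commutes with base change. Until Corollary \ref{alb}, assume that $B$ is a curve, and suppress Tate twists. Let $\Phi\in H^2(X)$ be the class of a fibre, put $w=c_1(\omega)/(2g-2)$, and identify $H=H^1(A)$ with its image in $H^1(X)$. Let $\langle\,,\rangle$ be the symplectic form on $H$ given by cup product on a fibre.

The classes $1$, $w$ and a basis of $H$ restrict to a basis of the cohomology of each fibre. By the Leray--Hirsch theorem they form a basis of $H^*(X)$ over $H^*(B)$. In particular
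\begin{equation}\label{lh}
H^2(X)=\Q_\ell w\oplus\Q_\ell\Phi\oplus\left(H^1(B)\otimes H\right).
\end{equation}

The N\'eron--Severi group of $A$ is unchanged by extension of algebraically closed fields. So there is a symmetric ample class $\theta\in\Pic(A)_\Q$ whose pullback to the Jacobian of the geometric generic fibre is the class of a symmetric theta divisor.

\begin{lemma}\label{prim}
For every $a\in H$, one has $f_*(wa)=0$ and $c(\theta a)=0$.
\end{lemma}

\begin{proof}
Pullback along a finite cover of $B$ is injective on $H^1(B)$. I may therefore assume that $\omega$ is linearly equivalent to $\sum_in_is_i$ plus a sum of fibres, where the $s_i$ are sections of $f$. Since $f_*(\Phi a)=0$, and pullback on $H^1(A)$ is additive in the morphism to $A$,
\[ f_*(c_1(\omega)a)=\sum_in_i(\iota s_i)^*a=\Big(\sum_in_i\,\iota s_i\Big)^*a. \]
The morphism $\sum_in_i\,\iota s_i:B\rightarrow A$ is $\varphi(\omega^{2g-2}\otimes\omega^{-(2g-2)})=0$. This proves the first claim.

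On the geometric generic fibre, choose a divisor class $e$ of degree one with $(2g-2)e=\omega$, and put $\kappa=(g-1)e$. There $\iota(x)=(2g-2)\varphi(x-e)$. By Riemann's theorem, the symmetric theta divisor $W_{g-1}-\kappa$ pulls back under $x\mapsto x-e$ to the class $\kappa+e=ge$. Thus $\iota^*\theta$ is a rational multiple of $\omega$ in the rational Picard group of the generic fibre. All fibres of $f$ are irreducible, so $\iota^*\theta\in\Q w+\Q\Phi$ in $H^2(X)$. The second claim now follows from the first.
\end{proof}

\begin{theorem}\label{crit}
If $c=0$, then $f$ is isotrivial.
\end{theorem}

\begin{proof}
Identify $H^4(X)$ with $\Q_\ell$, and put $w_0=w-\frac12(w^2)\Phi$. Then $w_0^2=\Phi^2=0$ and $w_0\Phi=1$. By \eqref{lh}, for $a,b\in H$ one can write
\[ ab=\langle a,b\rangle w_0+s(a,b)\Phi+\tau(a,b), \]
where $s$ is a bilinear form and $\tau(a,b)\in H^1(B)\otimes H$. For any $d\in H$, the hypothesis and Lemma \ref{prim} give
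\[ 0=f_*(abd)=f_*(\tau(a,b)d). \]
The last term is the contraction of $\tau(a,b)$ with $d$ under $\langle\,,\rangle$. As this form is non-degenerate, $\tau=0$.

Since $a$ has odd degree, $(ab)^2=0$, and therefore
\[ 2\langle a,b\rangle s(a,b)=0\qquad\text{for all }a,b\in H. \]
The first factor is a non-zero polynomial function on $H\times H$, so $s=0$. Now $H^2(A)$ is spanned by products of classes of degree one. Hence $\iota^*H^2(A)\subset\Q_\ell w_0$, and in particular $(\iota^*\theta)^2=0$. Because $\theta$ is ample, $\iota$ is not generically finite onto its image.

The image of $\iota$ is thus an irreducible curve. Let $\Gamma/k$ be its normalisation, through which $\iota$ factors. The geometric generic fibre $X_{\bar\eta}$ surjects onto $\Gamma_{\bar\eta}$. The isomorphism $H^1(A)\rightarrow H^1(X_{\bar\eta})$ factors through $H^1(\Gamma)$, so $\Gamma$ has genus at least $g$. Factor the surjection as a power of relative Frobenius followed by a separable map $X_{\bar\eta}^{(p^r)}\rightarrow\Gamma_{\bar\eta}$. Since $g\geq2$, Riemann--Hurwitz shows that the separable map is an isomorphism. Thus $X_{\bar\eta}$ is the base change of the curve $\Gamma^{(p^{-r})}$ over $k$, and $f$ is isotrivial.
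\end{proof}

\begin{remark}
Smoothness of \emph{all} the fibres is essential, and enters through \eqref{lh}. Moret-Bailly's pencils of genus two curves \cite{MB81} are non-isotrivial and have base $\P^1$, but they have reducible fibres.
\end{remark}

The criterion restricts the possible bases of such families. The following consequence is not needed later.

\begin{corollary}\label{alb}
Let $B/k$ be a smooth, connected, projective variety, and $X\rightarrow B$ a smooth projective family of curves of genus $g\geq2$ with a level $n$ structure, where $n\geq3$ is prime to $p$. Suppose that the Jacobian of the geometric generic fibre is isogenous to the base change of an abelian variety $A/k$; this holds, for example, if the fibres are supersingular. If $B\rightarrow\mathcal M_g$ has finite fibres, then the Albanese morphism of $B$ is finite.
\end{corollary}

\begin{proof}
Homomorphisms between abelian varieties with rational $n$-torsion are defined over the ground field \cite{Sil92}. They extend to homomorphisms of abelian schemes over a normal base \cite[I.2.7]{FC90}. So there is an isogeny $\varphi$ as above. Let $C$ be the normalisation of an irreducible curve in $B$ contracted by the Albanese morphism. Then $H^1(B)\rightarrow H^1(C)$ is zero, so the cylinder map of $X_C\rightarrow C$ vanishes. By Theorem \ref{crit} this family is isotrivial, a contradiction.
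\end{proof}

\section{Complete families of curves of genus three}

I will now construct the families to which Theorem \ref{crit} is applied, by transplanting Moret-Bailly's pencil from a supersingular surface to a threefold.

Let $E/k$ be a supersingular elliptic curve, so that the kernel of Frobenius on $E^2$ is $\alpha_p^2$. The subgroups of $\alpha_p^2$ isomorphic to $\alpha_p$ are parametrised by $\P^1$. Let $\mathcal H\subset\alpha_p^2\times\P^1$ be the universal one. I need the following facts, for which see \cite{MB81}, \cite{Oor75} and \cite[\S9]{LO98}.

\begin{itemize}
\item There is a polarisation $\mu$ of $E^2$ with kernel $\alpha_p^2$, and it descends to a principal polarisation on $(E^2\times\P^1)/\mathcal H$.
\item The $a$-number $\dim\mathrm{Hom}(\alpha_p,E^2/\mathcal H_t)$ is $2$ for a finite non-empty set of $t\in\P^1(k)$, and $1$ for all other $t$.
\end{itemize}

\begin{lemma}\label{pencil}
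Let $A/k$ be an abelian threefold of $p$-rank one. There is a principally polarised abelian scheme $\mathcal A/\P^1$, isogenous to $A\times\P^1$, whose closed fibres are not all isomorphic.
\end{lemma}

\begin{proof}
After an isogeny, $A$ has a principal polarisation $\lambda$. Write
\[ A[p^\infty]=\mu_{p^\infty}\times G\times\Q_p/\Z_p. \]
The local-local group $G$ has height four and dimension two, so all its slopes are $1/2$, and it is isogenous to $E^2[p^\infty]$. The polarisation $\lambda$ puts the two outer factors in perfect duality and induces a quasi-polarisation of $G$.

Up to quasi-isogeny, quasi-polarisations of $E^2[p^\infty]$ correspond to non-degenerate Hermitian forms of rank two over the quaternion division algebra over $\Q_p$. Any two such forms are isometric, because they are diagonalisable and the reduced norm is surjective. Hence there is a quasi-isogeny $G\rightarrow E^2[p^\infty]$ carrying $\lambda|_G$ to $\mu$.

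Extend it by the identity on the outer factors. The result is induced by a $p$-power quasi-isogeny from $A$ to an abelian variety $A'$ with
\[ A'[p^\infty]=\mu_{p^\infty}\times E^2[p^\infty]\times\Q_p/\Z_p. \]
The transport $\lambda'$ of $\lambda$ to $A'$ is a positive rational multiple of a polarisation, and it is integral at every prime. So it is a polarisation, and its kernel is $\ker\mu=\alpha_p^2$.

Put $\mathcal A=(A'\times\P^1)/\mathcal H$. Whether $\lambda'$ descends to an isomorphism $\mathcal A\rightarrow\mathcal A^\vee$ can be checked on $p$-divisible groups, where it follows from the descent of $\mu$. This isomorphism is a polarisation, since its pullback to $A'\times\P^1$ is. Finally, $\mathcal A_t$ has the same $a$-number as $E^2/\mathcal H_t$, and this is not constant in $t$.
\end{proof}

\begin{proposition}\label{family}
Let $A/k$ be a simple abelian threefold of $p$-rank one. Then there is a non-isotrivial smooth projective family $X\rightarrow B$ of curves of genus three, over a smooth projective curve, such that $\Pic^0_{X/B}$ is isogenous to $A\times B$.
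\end{proposition}

\begin{proof}
Let $\mathcal A/\P^1$ be as in Lemma \ref{pencil}. All its geometric fibres are simple. By Oort and Ueno \cite{OU73}, an indecomposable principally polarised abelian threefold over an algebraically closed field is the Jacobian of a smooth curve. Apply this to the geometric generic fibre. By the stable reduction theorem there are then a finite cover $B\rightarrow\P^1$, with $B$ smooth, and a stable curve $X\rightarrow B$ whose generic fibre is smooth with Jacobian $\mathcal A_{k(B)}$.

The semi-abelian schemes $\Pic^0_{X/B}$ and $\mathcal A_B$ have the same generic fibre, so they are isomorphic \cite[I.2.7]{FC90}. Hence each fibre of $X$ is of compact type and has simple Jacobian. A singular stable curve of compact type has at least two components of positive genus, so its Jacobian is not simple. Therefore $X\rightarrow B$ is smooth. It is not isotrivial, because the Jacobians of its closed fibres are not all isomorphic.
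\end{proof}

\section{Monodromy and specialisation}

The results of the last two sections produce a non-zero piece of the primitive cohomology of a simple threefold of $p$-rank one. To obtain the rest I work at a generic point of the moduli space, and then specialise.

Fix $n\geq3$ prime to $p\ell$, and let $\mathcal A_{3,n}/\overline\F_p$ be the fine moduli scheme of principally polarised abelian threefolds with symplectic level $n$ structure. Let $V\subset\mathcal A_{3,n}$ be the reduced closed subscheme where the $p$-rank is at most one. By \cite{NO80}, $V$ has pure dimension four, and the locus of $p$-rank zero has dimension three. Hence the set $Z\subset V$ of smooth points of $p$-rank one is open and dense. It is stable under the $\ell$-adic Hecke correspondences, since these are \'etale and preserve the $p$-rank.

\begin{theorem}[{\cite[Proposition 4.4]{Cha05}}]\label{chai}
Let $Z'\subset\mathcal A_{g,n}$ be a smooth locally closed subvariety, stable under the $\ell$-adic Hecke correspondences, none of whose generic points is supersingular. Then the $\ell$-adic monodromy group of the universal abelian scheme over each component of $Z'$ is Zariski dense in $\mathrm{Sp}_{2g}$.
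\end{theorem}

\begin{proposition}\label{generic}
Let $F$ be the function field of a component of $Z$, and $A/\overline F$ the corresponding abelian threefold. Then $A$ has an intermediate Jacobian.
\end{proposition}

\begin{proof}
By Theorem \ref{chai}, the group $\mathrm{Aut}(\overline F/F)$ acts on $H^1(A)$ through a Zariski dense subgroup of $\mathrm{Sp}_6$. The same is then true of its open subgroups, so $\End(A)=\Z$. In particular $A$ is simple, and all its ample classes are proportional to the principal polarisation $\theta$. There is an orthogonal decomposition
\[ H^3(A)=\theta H^1(A)\oplus P \]
for the Poincar\'e pairing, in which the primitive part $P$ is an irreducible representation of $\mathrm{Sp}_6$ of dimension $14$.

Let $N\subset H^3(A)$ be the sum of the images of all morphisms $\h^1(J)(-1)\rightarrow\h^3(A)$, as $J$ ranges over abelian varieties over $\overline F$. Conjugating $J$ and the morphism shows that $N$ is stable under $\mathrm{Aut}(\overline F/F)$. Taking $J=A$ shows that $\theta H^1(A)\subset N$.

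Apply Proposition \ref{family} over $k=\overline F$, and let $f:X\rightarrow B$, $\iota$ and $c$ be as in \S\ref{seccrit}. The map
\[ c^t=\iota_*f^*:H^1(B)(-1)\rightarrow H^3(A) \]
is induced by a correspondence, so its image lies in $N$. It is the Poincar\'e transpose of $c$. By Theorem \ref{crit} it is non-zero, and by Lemma \ref{prim} its image is orthogonal to $\theta H^1(A)$. Thus $N\cap P\neq0$, and irreducibility gives $N=H^3(A)$.

Finitely many morphisms suffice to span $N$. Taking the product of the corresponding abelian varieties gives a single morphism which is surjective on cohomology, and Proposition \ref{split} applies.
\end{proof}

\begin{theorem}\label{ij}
Every abelian threefold $A/k$ of $p$-rank at most one has an intermediate Jacobian.
\end{theorem}

\begin{proof}
After an isogeny and a choice of level structure, $A$ defines a $k$-point of $V$. Let $y\in V$ be its image. By Lemma \ref{spec}(1), it suffices to treat the fibre of the universal abelian scheme over any one algebraically closed extension of the residue field of $y$.

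If $y$ is a generic point of $V$, this is Proposition \ref{generic}. Otherwise choose a component of $V$ containing $y$, with function field $F$, blow up the closure of $y$ in it, and normalise. A suitable component of the exceptional divisor gives a discrete valuation ring $R$ with fraction field $F$, essentially of finite type over $\overline\F_p$, and centred at $y$. Now apply Proposition \ref{generic} and Lemma \ref{spec}(2) to the pullback of the universal abelian scheme to $R$.
\end{proof}

\begin{remark}
At a generic point of $V$ the intermediate Jacobian is isogenous to $A\times J_0$, where $J_0$ has dimension seven and $H^1(J_0)\cong P(1)$. The monodromy of $J_0$ is thus a non-minuscule representation of $\mathrm{Sp}_6$, which cannot happen in characteristic zero. Abelian varieties with exotic monodromy in characteristic $p$ were constructed by a different method by B\"ultel \cite{Bul05}.
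\end{remark}

\section{Consequences for algebraic cycles}

It remains to translate Theorem \ref{ij} into statements about Chow groups.

\begin{theorem}\label{main}
For an abelian threefold $A/k$ the following are equivalent:
\begin{enumerate}
\item $A$ has $p$-rank at most one;
\item $H^3(A,W\mathcal O_A)_\Q=0$;
\item $A$ has an intermediate Jacobian;
\item $I(A_\Omega)^{*3}=0$ for every algebraically closed $\Omega\supset k$;
\item the zero-cycles on $A$ are universally supported on a divisor.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Leftrightarrow$(2). The group in (2) is the part of $H^3_{\mathrm{cris}}(A)_\Q=\bigwedge^3H^1_{\mathrm{cris}}(A)_\Q$ of slopes $<1$ \cite[II.3]{Ill79}. The sum of the three smallest slopes of $H^1_{\mathrm{cris}}(A)$ is $0$, $1/2$ or $1$ when the $p$-rank is $3$, $2$ or $1$ respectively. When the $p$-rank is zero it is $1$ or $3/2$.

(1)$\Rightarrow$(3). This is Theorem \ref{ij}.

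(3)$\Rightarrow$(4). One has
\[ I(A_\Omega)^{*3}_\Q=\CH^3(\h^3(A_\Omega))\cong\CH^2(\h^1(J_\Omega))=0. \]
Moreover $I(A_\Omega)^{*3}$ lies in the kernel of the Albanese map. That kernel is torsion-free by Roitman's theorem, whose $p$-primary part is due to Milne \cite{Mil82}.

(4)$\Rightarrow$(5). Choose an irreducible curve $C\subset A$ through $0$ which generates $A$. Then $D=C+C$ is a divisor, and $C+C+C=A$. For $x,y,z\in C(\Omega)$, the relation
\[ ([x]-[0])*([y]-[0])*([z]-[0])=0 \]
expresses $[x+y+z]$ as a cycle supported on $D_\Omega$.

(5)$\Rightarrow$(2). This is the argument of Bloch and Srinivas \cite{BS83}, applied to slopes as in \cite{Esn03}. Taking $\Omega=\overline{k(A)}$ decomposes the diagonal in $\CH^3(A\times A)_\Q$ as a cycle supported on $D\times A$ plus one supported on $A\times D'$, for some divisor $D'$. Let $S$ and $S'$ be smooth projective alterations of the components of $D$ and $D'$. Both cycles lift, with rational coefficients, to $S\times A$ and $A\times S'$. The identity of $H^3_{\mathrm{cris}}(A)_\Q$ is then a sum of two Frobenius-equivariant maps, factoring through $H^3_{\mathrm{cris}}(S)_\Q$ and $H^1_{\mathrm{cris}}(S')_\Q(-1)$ respectively. Both of these have all slopes in $[1,2]$, the first by Poincar\'e duality on the surface $S$.
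\end{proof}

\begin{corollary}\label{conseq}
Let $A/k$ be an abelian threefold of $p$-rank at most one.
\begin{enumerate}
\item There is a divisor $D\subset A$ such that $H^3(A)\rightarrow H^3(A\setminus D)$ is zero.
\item Algebraic and numerical equivalence agree on $\CH^*(A)_\Q$.
\item If $A$ is defined over a finitely generated field $F$, and $C/F$ is a smooth projective curve, then every $\ell$-adic Tate class on $A\times C$ is algebraic.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{ij}, $H^3(A)$ is the image of $H^1(C')(-1)$ under a two-dimensional cycle on $C'\times A$, for some curve $C'$. Any divisor containing the projection of its support to $A$ satisfies (1).

For (2), only codimension two needs discussion. The motives $\h^0(A)$, $\h^1(A)$, $\h^5(A)\cong\h^1(A)(-2)$ and $\h^6(A)$ have trivial $\CH^2$, so
\[ \CH^2(A)_\Q=\CH^2(\h^2(A))\oplus\CH^2(\h^3(A))\oplus\CH^2(\h^4(A)). \]
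Correspondences identify the first summand with $\CH^3(\h^4(A))$, which consists of zero-cycles of degree zero, and the second with $\Pic^0(J)_\Q$. Both summands are therefore algebraically trivial. The third is identified with $\CH^1(\h^2(A))=\mathrm{NS}(A)_\Q$, which contains no non-zero numerically trivial class.

For (3), I may replace $F$ by a finite extension, over which $J$ and the isomorphism of motives are defined. Correspondences then give an isomorphism
\[ H^4(A\times C)(2)\cong H^2(A)(1)\oplus\left(H^1(J)\otimes H^1(C)\right)(1)\oplus H^2(A)(1). \]
The Tate classes in each summand are algebraic, by the Tate conjecture for divisors on $A$ and on $J\times\mathrm{Jac}(C)$. Codimension one follows from the Tate conjecture for divisors on $A\times\mathrm{Jac}(C)$, and codimension three then follows by hard Lefschetz.
\end{proof}

The Ceresa cycle $[C]-[-1]_*[C]$ of a curve in its Jacobian is homologically trivial. Part (2) therefore gives the following.

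\begin{corollary}
Let $C/k$ be a smooth projective curve of genus three and $p$-rank at most one. Then a non-zero multiple of the Ceresa cycle of $C$ is algebraically equivalent to zero.
\end{corollary}

\end{document}
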